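\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Higher Linking Numbers]{Higher Linking Numbers and the Tame Fontaine-Mazur Conjecture}
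\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11R32, 11R34, 11R45, 11F80, 20E18}
\begin{abstract}
Let $p$ be odd and let $G_S$ be the pro-$p$ Galois group of $\Q$ with ramification restricted to a set $S$ of $d$ primes $q\equiv1$ mod $p$. We prove that, as $S$ varies, the Frobenius words in Koch's presentation of $G_S$ are equidistributed to a depth proportional to $d$. We deduce that, for any just infinite $p$-adic analytic pro-$p$-group $H$ with $p$ large in terms of $\dim H$, the ramification sets of tame $H$-extensions of $\Q$ have density exponentially small in $d$. We also show that, as $p\to\infty$, almost every $G_S$ with $d\le p^c$ has no non-trivial representation in $\GL_2(\Z_p)$. Finally we obtain, for every finite $p$-group $H$, the asymptotic number of $H$-extensions of $\Q$ ordered by the product of their ramified primes.
\end{abstract}
\maketitle

\section{Statement of Results}
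Fix an odd prime $p$ and call a prime $q$ {\bf tame} if $q\equiv1$ mod $p$. For a finite set $S$ of primes we write $G_S$ for the largest pro-$p$-quotient of $\Gal(\overline\Q/\Q)$ in which only primes of $S$ ramify. For these groups the Tame Fontaine-Mazur Conjecture (\cite{FM}, Conj.~5a) reads as follows.

\begin{conjecture}\label{TFM}
If $S$ is a finite set of tame primes then $G_S$ has no infinite $p$-adic analytic quotient.
\end{conjecture}

An infinite analytic pro-$p$-group has a quotient which is {\bf just infinite}, i.e., infinite with all non-trivial closed normal subgroups open. It is therefore enough to exclude such quotients. The fields involved are totally real, so the modularity theorems for odd representations do not apply.

If $S=\{q_1,\ldots,q_d\}$ we have Koch's presentation
$$
G_S=\langle x_1,\ldots,x_d\mid y_ix_iy_i^{-1}=x_i^{q_i}\rangle,
$$
where $x_i$ generates inertia at $q_i$ and the word $y_i$ represents a Frobenius element. The linear terms of the $y_i$ are the linking numbers of $S$. Labute \cite{La} builds from them a Lie algebra $\mathfrak l_S$ over $\F_p$. When no $q_i$ is $1$ mod $p^2$, he shows that a non-trivial homomorphism $G_S\to\GL_n(\Z_p)$ which is trivial mod $p$ gives a non-trivial representation of $\mathfrak l_S$, and he decides when these exist for $d=3$, $n<p$. Feuerpfeil \cite{Fe} has extended the method, for uniform quotients, to all tame primes. For fixed $p$ and large $d$, however, Labute's criterion almost never applies: $S$ will contain a triple $S'$ with $\mathfrak l_{S'}\cong sl_2(\F_p)$, and $\mathfrak l_S$ maps onto $\mathfrak l_{S'}$. One then needs the higher terms of the $y_i$, which are the higher linking numbers or Milnor invariants of $S$ (cf.~\cite{Mo}). In this paper we control these terms statistically.

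The {\bf upper density} of a collection of $d$-element sets of tame primes is the upper limit, as $x\to\infty$, of the proportion of $d$-element sets of tame primes $\le x$ which belong to it. For a pro-$p$-group $H$ let $\delta_H(d)$ be the upper density of the sets $S$ for which there is a continuous surjection $G_S\to H$ ramified at every prime of $S$.

\begin{theorem}\label{main}
For every $D\ge1$ there are $p_0$ and $c>0$ with the following property. If $p\ge p_0$ and $H$ is a just infinite $p$-adic analytic pro-$p$-group of dimension $D$, there is a constant $K=K(H)$ such that
$$
\delta_H(d)\le p^{K-cd}\qquad\text{for all }d\ge1.
$$
\end{theorem}

There is no hypothesis on a residual representation or on the primes mod $p^2$, and $H$ need not be uniform. In dimension two we can treat all representations of $G_S$ at once.

\begin{theorem}\label{GL2}
There are absolute constants $p_0$ and $c>0$ such that, for $p\ge p_0$ and all $d$, the $d$-element sets $S$ for which $G_S$ has a non-trivial continuous homomorphism into $\GL_2(\Z_p)$ have upper density at most $d\,p^{-c}$.
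\end{theorem}

Both results come from an equidistribution theorem, whose simplest case we now state. The words $y_i$ depend on a choice of decomposition groups and of liftings to the free group. We make these choices at random, as explained in Section~2.

\begin{theorem}\label{equi}
Let $H$ be a finite $p$-group of class $s\ge1$, let $d>s$, and let $g_1,\ldots,g_d$ be elements of $H$ any $d-s$ of which generate $H$. Let $(q_1,\ldots,q_d)$ run over the tuples of distinct tame primes $\le x$. Then the value of $(y_1,\ldots,y_d)$ at $x_i=g_i$ becomes equidistributed in $H^d$ as $x\to\infty$.
\end{theorem}

In this range the $y_i$ thus behave like random words, as in the heuristic of Boston and Ellenberg \cite{BE}. The general form, Theorem~\ref{gen}, is precise enough to count the finite quotients of the groups $G_S$.

\begin{theorem}\label{count}
Let $H\ne1$ be a finite $p$-group and let $b$ be the number of conjugacy classes of non-trivial cyclic subgroups of $H$. For a prime $q\ne p$ let $m_q$ be the number of non-trivial conjugacy classes of $H$ fixed by the $q$-th power map, and let $m_p=0$. The number of continuous surjections $\Gal(\overline\Q/\Q)\to H$ which are unramified at $p$ and whose ramified primes have product at most $X$ is
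$$
\frac{X(\log X)^{b-1}}{(b-1)!}\prod_q\Bigl(1+\frac{m_q}q\Bigr)\Bigl(1-\frac1q\Bigr)^b+O_{H,\epsilon}\bigl(X(\log X)^{b-2+\epsilon}\bigr).
$$
\end{theorem}

This is the Malle-Bhargava asymptotic, conjectured for these groups by Koymans and Pagano \cite{KP}. For abelian groups see \cite{Wo}, and for groups of class two see \cite{KP} and \cite{AB}. Koymans and Pagano discovered that ramification at $p$ can raise the power of the logarithm. Theorem~\ref{wild} covers that case as well.

We do not prove Conjecture~\ref{TFM}, nor that $\delta_H(d)=0$ for a fixed $d$. Our method says nothing about the way $y_i$ involves $x_i$ itself, which is a higher form of the spin of a prime \cite{FIMR}. We remove these terms by taking differences over cubes of primes, an idea due to Smith \cite{Sm} in the setting of class groups and Selmer groups. To carry it out for non-abelian groups we use Gowers' box inequality and the cube groups of Host and Kra (cf.~\cite{GT}, Appendices B and E). The analytic input is the averaged Chebotarev theorem of Lemke Oliver and Smith \cite{LS}. All results are unconditional.

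\section{Koch presentations}
Embed $\overline\Q$ in $\mathbb C$ and let $\cG=\Gal(\overline\Q/\Q)$. Let $\kappa:\cG\to1+p\Z_p$ be the pro-$p$ part of the cyclotomic character. The letter $\Gamma$ always denotes a finite quotient of $1+p\Z_p$. A finite set consisting of $p$ and of tame primes will be called {\bf admissible}. All homomorphisms are continuous.

For $q$ tame or equal to $p$, the maximal pro-$p$-quotient of a decomposition group at $q$ has two generators $\tau_q,\sigma_q$, and its inertia subgroup is the normal closure of $\tau_q$. For $q=p$ it is free, and we take $\kappa(\tau_p)=1+p$. For tame $q$ we take for $\sigma_q$ a Frobenius element and we normalize $\tau_q$ by
$$
\tau_q(q^{1/p^j})=e^{2\pi i/p^j}q^{1/p^j}\qquad(j\ge1).
$$
The defining relation is then $\sigma_q\tau_q\sigma_q^{-1}=\tau_q^q$.

We call $(\tau_q,\sigma_q)$ a {\bf marking} at $q$. To choose it at random, fix one marking, conjugate it by a Haar distributed element of $\cG$, and restore the normalization by replacing $\tau_q$ with a power. We do this independently for all $q$. The law of a marking is invariant under conjugation by $\Gal(\overline\Q/\Q(\mu_{p^\infty}))$.

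For $T$ admissible let $F_T$ be the free pro-$p$-group on the $x_t$, $t\in T$. Koch's theorem (\cite{Ko}, Chapter~11) states that $x_t\mapsto\tau_t$ defines a surjection $F_T\to G_T$ whose kernel $R_T$ is normally generated by the relators
$$
y_tx_ty_t^{-1}x_t^{-t}\qquad(t\in T,\ t\ne p),
$$
where $y_t$ is any lifting of $\sigma_t$. Given the markings, we choose the $y_t$, $t\in T$, independently and Haar distributed in their cosets of $R_T$. If $T\subseteq\Omega$ are admissible then the projection $F_\Omega\to F_T$ maps $R_\Omega$ onto $R_T$. It therefore carries the random words for $\Omega$ to the random words for $T$.

Let $\cI$ be a finite non-empty set of tame primes disjoint from $T$. We put
$$
\varepsilon_B(T,\cI)=\sup_{L,f}\ \bigl|\,\E_{q\in\cI}f({\rm Frob}_q)-\E_{\sigma\in\Gal(L/\Q(\mu_p))}f(\sigma)\bigr|.
$$
Here $\E$ denotes the mean, $L$ runs over the Galois extensions of $\Q$ of degree $\le B$ which are $p$-extensions of $\Q(\mu_p)$ unramified outside $T$, and $f$ runs over the class functions on $\Gal(L/\Q)$ with $|f|\le1$.

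The next result says that, when a prime $q$ is added to $T$, the terms of the old words which are linear in $x_q$ are equidistributed. For linking numbers compare \cite{FHL}. The use of duality to control an auxiliary prime follows \cite{Ra}.

\begin{proposition}\label{one}
Let $Q$ be a finite $p$-group generated by elements $g_t$ $(t\in T)$ and $m$, and suppose that the normal closure $M$ of $m$ is abelian. Let $q$ be uniformly distributed in $\cI$, define $\alpha:F_{T\cup\{q\}}\to Q$ by $x_t\mapsto g_t$, $x_q\mapsto m$, and let
$$
Z=\bigl((\alpha(y_t))_{t\in T},\ \alpha(y_q)M\bigr)\in Q^T\times Q/M.
$$
If $B$ is large enough in terms of $p$ and $|Q|$ then
$$
|\Pr(Z=hz)-\Pr(Z=h)|\le B^{|T|}\varepsilon_B(T,\cI)
$$
for all $h\in Q^T\times Q/M$ and $z\in M^T\times Q/M$.
\end{proposition}

\begin{proof}
Assume $Q\ne1$, let $p^e$ be its exponent and let $|\Gamma|=p^e$. We replace $Q$ by the subgroup of $Q\times\Gamma$ generated by $(g_p,1+p)$, $(m,1)$ and the $(g_t,1)$ with $t\ne p$. This does not change $M$, and the result for the old group follows by summing over fibres. We write $\kappa$ also for the projection $Q\to\Gamma$. Then $\kappa\alpha(y_t)$ is the class of $t$ for tame $t$, and elements of $Q$ can be raised to exponents in $\Gamma$.

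{\it Step 1: Reduction to homomorphisms.} Write $h=((h_t),h_q)$ and $g_q=m$. Let $R$ be the normal closure in $Q$ of the elements
$$
r_t=h_tg_th_t^{-1}g_t^{-\kappa(h_t)}\qquad(t\in T\cup\{q\},\ t\ne p).
$$
Note that $r_q$ is a well-defined element of $M$. Put $E=Q/R$, $M_0=MR/R$ and $\overline E=Q/MR$. Let $\cE$ be the event that there is a homomorphism $G_{T\cup\{q\}}\to E$ with
$$
(\tau_t,\sigma_t)\mapsto(g_t,h_t)\ \ (t\in T),\qquad\tau_q\mapsto m,\qquad\sigma_q\mapsto h_q\ {\rm mod}\ M_0.
$$
Let $\overline\cE\supseteq\cE$ be the event that there is $\overline\phi:G_T\to\overline E$ with $(\tau_t,\sigma_t)\mapsto(g_t,h_t)$ for $t\in T$. These events do not depend on the liftings $y_t$.

If $Z=h$ then $\cE$ holds by Koch's theorem. Conversely, if $\cE$ holds then $Z\equiv h$ mod $R$, so that $\alpha$ maps the relators to elements congruent to the $r_t$ modulo $[R,Q]$. As $Q$ is a $p$-group, these elements normally generate $R$. Hence $\alpha(R_{T\cup\{q\}})=R$ and $Z$ is uniformly distributed in its class mod $R$. This gives
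$$
\Pr(Z=h)=\Pr(\cE)\,|R|^{-|T|}\,|MR/M|^{-1}.
$$
We will show that
\begin{equation}\label{goal}
\bigl|\Pr(\cE)-\Pr(\overline\cE)\,|M_0|^{-|T|}|\overline E|^{-1}\bigr|\le\varepsilon_B(T,\cI).
\end{equation}
Then $\Pr(Z=h)$ is within $\varepsilon_B(T,\cI)$ of $\Pr(\overline\cE)|MR|^{-|T|}|Q/M|^{-1}$. This number depends only on the cosets $h_tM$ with $t\in T$, and the proposition follows.

{\it Step 2: Counting liftings.} Fix markings at $T$ for which $\overline\cE$ holds. The map $\overline\phi$ is surjective and makes $M_0$ a $\cG$-module generated by $m$. Since $\kappa\overline\phi=\kappa$ and $r_t\in R$, the pair $(g_t,h_t)$ defines a lifting $\phi_t$ of $\overline\phi$ to $E$ on the decomposition group at $t\in T$. Fix also $q$ and its marking. We may suppose that $\overline\phi(\sigma_q)=h_q$, since otherwise $\cE$ fails. Let $\cS$ be the set of liftings $\phi:G_{T\cup\{q\}}\to E$ of $\overline\phi$ which satisfy $\phi(\tau_q)=m$ and are $M_0$-conjugate to $\phi_t$ at each $t\in T$.

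Conjugate the markings at $T$ by independent Haar distributed elements of the kernel of $\cG\to G_T\times\Gal(\Q(\mu_p)/\Q)$. This changes neither their law nor $\overline\phi$. Each $\phi\in\cS$ maps this kernel onto $M_0$, so it takes the required values on the new marking at $t$ with probability $|H^0(\Q_t,M_0)|/|M_0|$. At most one $\phi$ can do so for all $t$, because the $\tau$'s generate. So the conditional probability of $\cE$ is
\begin{equation}\label{prob}
|\cS|\,|M_0|^{-|T|}\prod_{t\in T}|H^0(\Q_t,M_0)|.
\end{equation}

Let $M_0^*={\rm Hom}(M_0,\mu_{p^e})$ and let $L$ be the field cut out by $\overline\phi$ and $\mu_{p^e}$. Complex conjugation is central in $\Gal(L/\Q)$ and acts by $-1$ on $M_0^*$. Hence
\begin{equation}\label{van}
H^0(\Gal(L/\Q),M_0^*)=H^1(\Gal(L/\Q),M_0^*)=0.
\end{equation}
Let $\cL_v\subseteq H^1(\Q_v,M_0)$ be zero for $v\in T\cup\{\infty\}$ and the unramified subgroup otherwise. The dual Selmer group is the group $\cD$ of classes in $H^1(\Q,M_0^*)$ unramified outside $T$. The composition factors of $M_0^*$ are all $\mu_p$, so Kummer theory gives $|\cD|\le|M_0|^{|T|}$. If $\cS$ is not empty, it is a torsor under the group of cocycles whose class lies in the Selmer group $H^1_\cL(\Q,M_0)$. The Greenberg-Wiles formula (\cite{NSW}, 8.7.9) reads
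$$
\frac{|H^1_\cL(\Q,M_0)|}{|\cD|}=\frac{|H^0(\Q,M_0)|}{|M_0|}\prod_{t\in T}|H^0(\Q_t,M_0)|^{-1},
$$
where $|M_0|$ comes from the real place. There are $|M_0|/|H^0(\Q,M_0)|$ coboundaries. Thus (\ref{prob}) equals $|\cD|\,|M_0|^{-|T|}$ when $\cS\ne\emptyset$.

It remains to decide when $\cS\ne\emptyset$. For $v\notin T$ choose an unramified local lifting $\phi_v$ of $\overline\phi$. By (\ref{van}) and Chebotarev's theorem, no non-zero class in $H^1(\Q,M_0^*)$ is everywhere locally trivial. By Poitou-Tate duality the same holds for $H^2(\Q,M_0)$. So $\overline\phi$ has a lifting $\phi_0:\cG\to E$, which we choose independently of $q$. Write $\phi_v=f_v\phi_0$ with $f_v$ a local cocycle. Since $r_q\in R$, there is a local cocycle $u$ at $q$ with $u(\tau_q)=m$. For a global cocycle $f$, we have $f\phi_0\in\cS$ if and only if
$$
f-f_v\in\cL_v\ \ (v\ne q),\qquad f-f_q-u\in\cL_q.
$$
By the Poitou-Tate sequence, such an $f$ exists if and only if
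$$
\langle u,\psi\rangle_q\prod_v\langle f_v,\psi\rangle_v=1\qquad\text{for all }\psi\in\cD,
$$
the local pairings being taken with values in $\mathbb C^*$. The product $c_\psi=\prod_v\langle f_v,\psi\rangle_v$ does not depend on $q$ or its marking. As $\psi$ is unramified at $q$, our normalization of $\tau_q$ gives $\langle u,\psi\rangle_q=\psi(\sigma_q)(m)$, once the sign of the pairings is suitably fixed. By orthogonality of characters of $\cD$, the conditional probability of $\cE$ is in all cases
$$
|M_0|^{-|T|}\sum_{\psi\in\cD}c_\psi\,\theta_\psi(\sigma_q),\qquad
\theta_\psi(\sigma)=\begin{cases}\psi(\sigma)(m)&\text{if }\overline\phi(\sigma)=h_q,\\0&\text{otherwise,}\end{cases}
$$
where we have fixed a cocycle in each class.

{\it Step 3: Averaging over $q$.} The function $\theta_\psi$ factors through one of the fields in the definition of $\varepsilon_B$, and $\sigma_q$ is uniformly distributed in its conjugacy class. So the mean of $\theta_\psi(\sigma_q)$ is within $\varepsilon_B(T,\cI)$ of the mean of $\theta_\psi$ on $\Gal(\overline\Q/\Q(\mu_p))$. For $\psi=0$ the latter is $|\overline E|^{-1}$. For $\psi\ne0$, the image of $\Gal(\overline\Q/L)$ under $\psi$ is a non-zero submodule of $M_0^*$ by (\ref{van}). It does not annihilate the generator $m$. Hence translation by some element of $\Gal(\overline\Q/L)$ multiplies $\theta_\psi$ by a constant $\ne1$, and the mean is zero. As $|\cD|\le|M_0|^{|T|}$, this proves (\ref{goal}).
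\end{proof}

\section{Boxes of primes}
Fix $B$ and let $X$ be large. A quantity is {\bf negligible} if it is $O((\log X)^{-a})$ for every $a$. Put
$$
X_0=\exp((\log\log X)^2),\qquad X_1=\exp((\log\log X)^{10}).
$$
We divide the tame primes into {\bf cells}. Each tame prime $\le X_1$ forms a {\bf small} cell. For each $j\ge0$, the tame primes in $(X_1(1+X_0^{-1})^j,X_1(1+X_0^{-1})^{j+1}]$ form a {\bf large} cell. A {\bf box} is a product $\cI_1\times\cdots\times\cI_d$ of distinct cells all of whose elements $(q_1,\ldots,q_d)$ satisfy $q_1\cdots q_d\le X$. We identify such an element with the integer $n=q_1\cdots q_d$, and we do not distinguish boxes which differ only in the order of the cells.

Let $K\ne\Q$ be Galois over $\Q$ of degree $\le B$, with absolute discriminant $\Delta_K$. Lemke Oliver and Smith (\cite{LS}, Definition~1.8 and Theorem~1.9) prove the following for $0<\epsilon<1$. There is $c>0$ such that, unless $K$ belongs to a set of {\bf bad} fields, every faithful irreducible character $\chi$ of $\Gal(K/\Q)$ satisfies
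\begin{equation}\label{cheb}
\sum_{q\le x}\chi({\rm Frob}_q)\ll x\exp(-c\sqrt{\log x})
\end{equation}
for $x\ge(\log\Delta_K)^{2+B/(2\epsilon)}$. Moreover, the number of bad fields with $\Delta_K\le\Delta$ is $O(\Delta^{2\epsilon})$.

We take $\epsilon=1/(8B)$. Let $r(K)$ be the product of the primes $\ne p$ ramified in $K$, so that $\Delta_K\ll r(K)^B$. Let $\mathcal R$ be the set of the $r(K)\ge X_0$ with $K$ bad. It has $O(x^{1/4})$ elements up to $x$. Call $n$ {\bf exceptional} if $\gcd(n,r)\ge\sqrt r$ for some $r\in\mathcal R$. Call a box {\bf good} if the proportion of its elements which are exceptional is at most $X_0^{-1/10}$.

\begin{lemma}\label{box}
{\rm(a)} Let $n,n'\le X$ be non-exceptional, let $T$ be an admissible set of divisors of $pnn'$, and let $\cI$ be a large cell. Then $\varepsilon_B(T,\cI\setminus T)$ is negligible, uniformly in these data.

{\rm(b)} The number of products $n\le X$ of distinct tame primes which lie in no good box is a negligible multiple of $X$.
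\end{lemma}

\begin{proof}
(a) Let $L$ be as in the definition of $\varepsilon_B$. A non-trivial irreducible character $\chi$ of $\Gal(L/\Q)$ is a faithful character for a subfield $K$, and $r(K)$ divides $nn'$. We claim that (\ref{cheb}) holds for $x\ge X_1$. If $r(K)\ge X_0$ then $K$ is not bad, since otherwise $n$ or $n'$ would be exceptional. As $\log\Delta_K\ll\log X$, the claim follows. If $r(K)<X_0$ we use the theorem of Lagarias and Odlyzko \cite{LO}, which gives (\ref{cheb}) for $\log x\ge10B(\log\Delta_K)^2$ apart from the term of an exceptional zero. By \cite{St} such a zero comes from a quadratic subfield. The only quadratic subfield of $L$ is that of $\Q(\mu_p)$, so this term is absorbed in the bound.

A large cell starting at $x$ has $\gg x/(X_0\log x)$ elements, and $|T|\ll\log X$. So (a) follows on expanding class functions in irreducible characters.

(b) If $\tau(r)$ is the number of divisors of $r$, the number of exceptional $n\le X$ is at most $X\sum_{r\in\mathcal R}\tau(r)r^{-1/2}\ll XX_0^{-1/5}$. So the boxes which are not good have $O(XX_0^{-1/10})$ elements in all. If $n$ lies in no box then either two of its prime factors lie in the same large cell, or $n>X(1+X_0^{-1})^{-\log X}$. Each happens for $O(XX_0^{-1}\log X)$ integers.
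\end{proof}

\section{Proof of Theorem~\ref{equi}}
Let $P$ be a finite $p$-group of class at most $s$, where $s\ge1$, generated by $g_0,\ldots,g_d$.

\begin{definition}
A set $A\subseteq\{1,\ldots,d\}$ is {\bf $s$-stable} if the normal closure of $\{g_i:i\in A\}$ does not change when at most $s$ indices are removed from $A$.
\end{definition}

Let $B$ be large in terms of $|P|$ and $s$, let $(q_1,\ldots,q_d)$ be uniformly distributed in a good box, and put $q_0=p$. We choose the words $y_q$ in $F_\Omega$, where $\Omega$ consists of $p$ and all tame primes $\le X$. Let $Y_l\in P$ be the image of $y_{q_l}$ under the map which sends $x_{q_i}$ to $g_i$ and the other generators to $1$. Put $Y=(Y_0,\ldots,Y_d)$. We write $a\approx a'$ if $|a-a'|\le C^d\nu$, where the constant $C$ and the negligible function $\nu$ depend only on $p$, $|P|$ and $s$.

\begin{theorem}\label{gen}
Let $A$ be an $s$-stable set of indices of large cells and let $N$ be the normal closure of $\{g_i:i\in A\}$. If $h,z\in P^{d+1}$ and $z_l\in N$ for all $l\notin A$, then $\Pr(Y=hz)\approx\Pr(Y=h)$.
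\end{theorem}

We first recall the cube groups. Put $N_0=P$, $N_1=N$ and $N_{k+1}=[N_k,N]$ for $k\ge1$. Then $[N_i,N_j]\subseteq N_{i+j}$. Let $J$ be a finite set and order its subsets so that smaller sets come first. For $z\in P$ and $I\subseteq J$ let $z^{[I]}$ be the function on subsets of $J$ which is $z$ on those containing $I$ and $1$ on the others. Every $P$-valued function on the subsets of $J$ is uniquely an ordered product $\prod_IW(I)^{[I]}$. Its {\bf coordinate} $W(I)$ depends only on its values on the subsets of $I$.

Let $\cC$ be the set of functions with $W(I)\in N_{|I|}$ for all $I$, and $\cC'$ the set of those with $W(I)\in N_{|I|+1}$ for all $I$. The classes $W(I)N_{|I|+1}$ are the {\bf reduced coordinates} of an element of $\cC$. For $i\in J$ let $\cC_i$ be the group generated by the $z^{[I]}$ with $i\in I$ and $z\in N_{|I|}$.

\begin{lemma}\label{cube}
The set $\cC$ is a group, $\cC'$ and $\cC_i$ are normal subgroups, and $[\cC_i,\cC_i]\subseteq\cC'$. The reduced coordinates are functions on $\cC/\cC'$.
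\end{lemma}

\begin{proof}
We have $[z^{[I]},w^{[I']}]=[z,w]^{[I\cup I']}$. By descending induction on $I$, the elements of $\cC$ whose coordinates before $I$ are trivial form a group normalized by all $w^{[I']}$ with $w\in N_{|I'|}$. The same holds for $\cC'$. The formula also shows that $\cC_i$ is normal. If $i\in I\cap I'$ then $|I|+|I'|\ge|I\cup I'|+1$, so $[\cC_i,\cC_i]\subseteq\cC'$. Elements with the same reduced coordinates are congruent mod $\cC'$, and the number of systems of reduced coordinates is $|\cC|/|\cC'|$. So these systems correspond bijectively to the cosets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}]
For $l\in A$ apply Proposition~\ref{one} and Lemma~\ref{box}(a) with $Q=P/N$, $q=q_l$ and $m=1$. They show that the law of $Y$ mod $N$ is invariant, up to $\approx$, under translation of the $l$-th entry. So it is enough to prove
\begin{equation}\label{fibre}
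\Pr(Y=h)\approx|N|^{-d-1}\Pr(Y\equiv h\ {\rm mod}\ N).
\end{equation}
We do this one layer $N_k/N_{k+1}$ at a time, for $1\le k\le s$, and we may assume $N_{k+1}=1$. For a character $\chi=(\chi_0,\ldots,\chi_d)$ of $N_k^{d+1}$ define $\Psi$ on $P^{d+1}$ by $\Psi(hz)=\chi(z)$ for $z\in N_k^{d+1}$ and $\Psi=0$ elsewhere. By Fourier inversion we have to show that $\E\,\Psi(Y)\approx0$ if $\chi\ne1$.

{\it Step 1: Choice of indices.} Choose $j$ with $\chi_j\ne1$, taking $j\in A$ if possible. The function $\chi_j([a_1,\ldots,a_k])$ on $N^k$ is non-trivial and multiplicative in each variable. By stability we can replace $a_1,\ldots,a_k$ in turn by conjugates of $g_{i_1},\ldots,g_{i_k}$, with distinct indices in $A\setminus\{j\}$, and keep the value $\ne1$. We obtain
$$
\zeta=[g_{i_1}^{u_1},\ldots,g_{i_k}^{u_k}]\in N_k,\qquad u_1,\ldots,u_k\in P,\qquad\chi_j(\zeta)\ne1.
$$
Let $I_0=\{i_1,\ldots,i_k\}$. Put $J=I_0\cup\{j\}$ if $j\in A$, and $J=I_0$ otherwise.

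{\it Step 2: Separating the variables.} Fix for the moment all the words $y_q$ and the primes $q_i$ with $i\notin J$. Define $\vartheta:F_\Omega\to\cC$ by sending $x_{q_i}$ to $g_i^{[\{i\}]}$ for $i\in J$, to $g_i^{[\emptyset]}$ for $i\notin J$, and the other generators to $1$. Let $W_l(I)$ be the coordinates of $\vartheta(y_{q_l})$. Then $Y_l=\prod_IW_l(I)$. As a function of $(q_i)_{i\in J}$, the coordinate $W_l(I)$ depends only on the $q_i$ with $i\in I\cup\{l\}$. Call the pair $(l,I)$ {\bf low} if $J\not\subseteq I\cup\{l\}$, and {\bf top} if $J\subseteq I\cup\{l\}$ and $l\notin I$. The pair $(j,I_0)$ is top.

We claim that $\Psi(Y)$ is determined by the low coordinates and the reduced top coordinates. If $j\in A$ then $|J|=k+1$. The top coordinates have $|I|\ge k$, so nothing is lost by reducing them, and the pairs which are neither low nor top have $I=J$ and trivial coordinate. If $j\notin A$ then $|J|=k$. For $l\notin J$ the only pair which is not low is the top pair $(l,J)$, and again nothing is lost. For $l\in J$ we have $\chi_l=1$ by the choice of $j$, so only $Y_l$ mod $N_k$ matters. This does not involve $W_l(J)$, and involves $W_l(J\setminus\{l\})$ only mod $N_k$. The claim follows.

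We can therefore write
$$
\Psi(Y)=\sum_a{\bf1}(\text{the low coordinates equal }a)\,\Phi_a,
$$
with at most $|P|^{(d+1)2^{s+1}}$ terms. Here $\Phi_a$ is a function of the reduced top coordinates and $|\Phi_a|\le1$. As $N_k$ is abelian, multiplying $W_j(I_0)$ by $\zeta$ multiplies $Y_j$ on the right by $\zeta$, and hence multiplies $\Phi_a$ by $\chi_j(\zeta)$.

{\it Step 3: Cubes.} The indicator function above is a product of functions each of which is independent of one of the $q_i$, $i\in J$. Apply the Cauchy-Schwarz inequality once for each $i\in J$, and then average over the words and the remaining primes. This gives the box inequality
$$
\bigl|\E\,{\bf1}(\cdots)\Phi_a\bigr|^{2^{|J|}}\le\E\,\Pi,\qquad\Pi=\prod_{\omega\in\{0,1\}^J}\Phi_a^\omega.
$$
Here $q_i^0,q_i^1$ are independent and uniform in $\cI_i$ for $i\in J$, and $q_i^0=q_i^1=q_i$ for $i\notin J$. The factor $\Phi_a^\omega$ is $\Phi_a$ evaluated at the primes $q_i^{\omega_i}$, and is conjugated if $\sum\omega_i$ is odd. It remains to show that $\E\,\Pi\approx0$.

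With all but negligible probability, $q_i^0\ne q_i^1$ for $i\in J$ and the elements $(q_i^0)$ and $(q_i^1)$ of the box are not exceptional. Put $q=q_{i_1}^0$ and fix all the other primes, which form an admissible set $T$. By Lemma~\ref{box}(a) we may assume that $\varepsilon_B(T,\cI_{i_1}\setminus T)$ is negligible. Let $\vartheta_\omega$ be the map $\vartheta$ for the vertex $\omega$, and let $Q$ be the image of
$$
\alpha=(\vartheta_\omega)_\omega:F_{T\cup\{q\}}\longrightarrow\prod_\omega\cC/\cC'.
$$
The order of $Q$ is bounded in terms of $|P|$ and $s$. The normal closure $M$ of $\alpha(x_q)$ lies in the image of $\prod_\omega\cC_{i_1}$, so it is abelian by Lemma~\ref{cube}. The word $y_q$ enters $\Pi$ only through top pairs $(i_1,I)$. For these $i_1\notin I$, so their coordinates are unchanged by multiplication by $\cC_{i_1}$. Hence $\Pi$ is a function of the variable $Z$ of Proposition~\ref{one}.

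Let $w$ be the word obtained from the expression for $\zeta$ by writing the $u$'s as words in the $g_i$ and then replacing each $g_i$ by $x_{q_i^0}$. Then $\alpha(w)\in M$, and $\vartheta_\omega(w)=1$ unless $\omega$ vanishes on $I_0$. The function $\vartheta_0(w)\in\cC$ is trivial on the subsets not containing $I_0$ and has the value $\zeta$ on $J$. As $N_{k+1}=1$, it equals $\zeta^{[I_0]}$.

Now multiply the entry of $Z$ belonging to $q_j^0\in T$ on the right by $\alpha(w)$. If $j\in J$, this entry is used only by the vertices with $\omega_j=0$. So in both cases the only factor of $\Pi$ which changes is the one with $\omega=0$, and it is multiplied by $\chi_j(\zeta)$. Proposition~\ref{one} gives $\E\,\Pi\approx\chi_j(\zeta)\,\E\,\Pi$. Hence $\E\,\Pi\approx0$.
\end{proof}

Now fix $d$ and let $(q_1,\ldots,q_d)$ be uniformly distributed among the tuples of distinct tame primes $\le x$. By Lemma~\ref{box}(b) with $X=x^d$, all but a proportion $o(1)$ of these tuples lie in good boxes whose cells are large and contained in $[1,x]$. So Theorem~\ref{gen} holds for this distribution with error $o(1)$. Theorem~\ref{equi} is the case $t=0$ of the following corollary, since the upper bounds then add up to $1$.

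\begin{corollary}\label{upper}
Let $H$ be a finite $p$-group of class at most $s$ generated by $g_1,\ldots,g_d$, and let $Y_i\in H$ be the value of $y_{q_i}$ at these elements, with $x_p\mapsto1$. Suppose that some $s$-stable set has normal closure $N$ of index at most $p^t$. Then for all $h\in H^d$ and $\gamma\in\Gamma^d$
$$
\limsup_{x\to\infty}\,\Pr(Y_i=h_i\text{ and }q_i\in\gamma_i\text{ for all }i)\le p^{t^3}|H|^{-d}|\Gamma|^{-d}.
$$
\end{corollary}

\begin{proof}
Take $P=H\times\Gamma$ and $g_0=(1,1+p)$. The value of $y_{q_i}$ in $P$ is $(Y_i,q_i)$. By (\ref{fibre}) we may replace $H$ by $H/N$, and so assume $|H|\le p^t$. For $t=0$ the result is Dirichlet's theorem. For $t\ge1$ the class of $P$ is at most $t$. Start with $A=\{1,\ldots,d\}$ and, as long as $A$ is not $t$-stable, remove at most $t$ indices so as to shrink the normal closure. This stops after at most $t$ steps, with a $t$-stable set $A$ omitting at most $t^2$ indices. By Theorem~\ref{gen} the $(Y_i,q_i)$ with $i\in A$ are asymptotically uniform in $P^A$ and independent of the others. For $i\notin A$ we keep only the condition $q_i\in\gamma_i$, which costs a factor $|H|\le p^t$ each time.
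\end{proof}

\section{Proof of Theorem~\ref{main}}
In this section $C$ denotes constants depending only on $D$. We use Oesterl\'e's theorem \cite{Oe} in the following form. If $V\subseteq\mathbb A^m_{\Q_p}$ is an algebraic set of dimension at most $e$, the image of $V(\Z_p)$ mod $p^k$ has at most $C'p^{ke}$ elements, where $C'$ depends only on $m$ and on the number and degrees of the equations. We also need to know that few layers of a chain of lattices can come close to this bound. Put $r=\binom{2D}{D}2^D+1$.

\begin{lemma}\label{shell}
Let $p$ be large in terms of $D$. Let $V\subseteq\mathbb A^{2D}_{\Q_p}$ have dimension at most $D$ and be defined by $D$ equations of degree at most $2$. Let $\fn_0\supseteq\cdots\supseteq\fn_r$ be open subgroups of $\Z_p^D$. Then, for some $j$, the set
$$
V_j=\{(\xi,\eta)\in V(\Z_p):\xi\in\fn_{j-1}\setminus\fn_j\}
$$
has at most $p^{D-1/2}$ elements mod $p$.
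\end{lemma}

\begin{proof}
Suppose there are counterexamples for infinitely many $p$, and take a non-principal ultraproduct. We get a valued field $\mathbf K$ with residue field $\mathbf k$, an algebraic set $V$ over $\mathbf K$ of the same kind, and disjoint sets $V_1,\ldots,V_r$ of integral points. Each $V_j$ is defined in $V$ by a Boolean combination of conditions stating that a linear form over $\mathbf K$ is integral. The reduction of $V_j$ lies in no $\mathbf k$-variety of dimension $<D$, because such a variety comes from varieties over the $\F_p$ with $O(p^{D-1})$ points.

By the compactness theorem, $V_j$ has a point $z_j$ in an elementary extension of $\mathbf K$ whose reduction has transcendence degree $\ge D$ over $\mathbf k$. Choose $D$ coordinates of $z_j$ with algebraically independent reductions. They generate a rational function field over $\mathbf K$ on which the valuation is the Gauss valuation. The field $\mathbf K(z_j)$ is a finite extension of it, and is the function field of a component of $V$. For each choice of coordinates, the degrees of these extensions add up to at most $2^D$ by B\'ezout's theorem. The number of extensions of a valuation is at most the degree. So there are fewer than $r$ possibilities for the valued field $\mathbf K(z_j)$ together with the point $z_j$. But this pair determines $j$, a contradiction.
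\end{proof}

Let $H$ be as in Theorem~\ref{main}, with Lie algebra $\mathfrak g$, and let $p>D+1$. We may assume that $H$ is a quotient of some tame $G_S$. Its open subgroups then have finite abelianization by class field theory. A non-zero radical of $\mathfrak g$ would give a non-trivial, hence open, abelian normal subgroup. So $\mathfrak g$ is semisimple. The kernel of the adjoint representation is finite, hence trivial. Thus $H$ embeds in $\GL_D(\Q_p)$ and is torsion free.

As $H$ is torsion free of dimension $<p$, the logarithm identifies $H$ with a Lie lattice $\fh\subset\mathfrak g$, and its closed normal subgroups with the ideals of $\fh$ (see \cite{GK}). Multiplicative and additive cosets of an ideal $\fn$ agree. Indeed, the terms of degree $j$ in the Hausdorff series have denominators of valuation at most $(j-1)/(p-1)$, while $D$ successive brackets map $\fn$ into $p\fn$. We write $H_k$ for the quotient of $H$ identified with $\fh/p^k\fh$. It has order $p^{kD}$, and so class at most $kD$.

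Every $\xi\in\fh\setminus p\fh$ generates an ideal containing some $p^t\fh$. By Nakayama's lemma the same $t$ serves for all elements congruent to $\xi$ mod $p^{t+1}\fh$. By compactness we can fix $t\ge1$ such that
\begin{equation}\label{t}
\text{every ideal not contained in $p\fh$ contains $p^t\fh$.}
\end{equation}
No element of $\fh\setminus p\fh$ is central in $H_{t+1}$, since $p^t\fh/p^{t+1}\fh$ is not cyclic. As conjugation is linear on $\fh$, it follows that the centre of $H_k$ has order at most $p^{tD}$.

\medskip
\noindent{\bf Local conditions.} If $\rho:G_S\to H$ sends $(\tau_q,\sigma_q)$ to $(\exp\xi,\exp\eta)$, then $\xi$ is an eigenvector of ${\rm Ad}(\exp\eta)$ with eigenvalue $q$, or is zero. So $(\xi,\eta)$ lies on
$$
V_\lambda:\ [\eta,\xi]=\lambda\xi,\qquad\lambda=\log q\ne0.
$$
On $V_\lambda$ the element $\xi$ is nilpotent, and the fibre above $\xi$ is a coset of its centralizer. Over $\overline\Q_p$ there are finitely many nilpotent orbits, so $\dim V_\lambda\le D$.

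For $U\subseteq\fh\setminus\{0\}$ and $1\ne q\in1+p\Z_p$, let $\cL_k(U,q)\subseteq H_k^2$ be the image of $V_{\log q}\cap(U\times\fh)$. Multiplying $\eta$ by a unit $u$ carries $V_\lambda$ to $V_{u\lambda}$. So this set is locally constant in $q$, and its size depends only on the valuation of $q-1$. Put
$$
\mu_k(U)=p^{-kD}\int|\cL_k(U,q)|\,dq,
$$
where $dq$ is the Haar probability measure on $1+p\Z_p$. Oesterl\'e's theorem gives $\mu_k(U)\le C$ for all $k$.

Call $U$ {\bf light} if $\mu_1(U)\le2p^{-1/2}$. For large $p$ there are two sources of light sets. First, $p\fh\setminus\{0\}$ is light, because $\xi$ then vanishes mod $p\fh$ and $\eta$ lies on the hypersurface $\det(\ad\,\eta-\lambda)=0$. Second, in any chain $\fn_0\supseteq\cdots\supseteq\fn_r$ of open ideals, one of the sets $\fn_{j-1}\setminus\fn_j$ is light. This follows from Lemma~\ref{shell} with $\lambda=p$, since the $q\equiv1$ mod $p^2$ have measure $1/p$.

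Given $U_1,\ldots,U_d$, consider the surjections $\phi:G_S\to H_k$ such that
$$
(\phi(\tau_{q_i}),\phi(\sigma_{q_i}))\in\cL_k(U_i,q_i)\qquad(1\le i\le d)
$$
and such that the $g_i=\phi(\tau_{q_i})$ have a $kD$-stable set with normal closure of index at most $p^{t'}$. We have $\phi(\sigma_{q_i})=Y_i$. Sum Corollary~\ref{upper} over all such tuples $(g_i)$ and let $|\Gamma|\to\infty$. This shows that the upper limit of the mean number of these $\phi$ is at most
\begin{equation}\label{moment}
p^{t'^3}\prod_i\mu_k(U_i).
\end{equation}

\medskip
\noindent{\bf A dichotomy.} Put $s=\lfloor d/(4r)\rfloor$ and $k=\lfloor s/D\rfloor$. We may assume $k\ge1$, by increasing $K$. Let $\rho:G_S\to H$ be surjective and ramified at every $q_i$, and put $\xi_i=\log\rho(\tau_{q_i})\ne0$. Let $A_0=\{i:\xi_i\notin p\fh\}$. We claim that one of the following holds.
\begin{itemize}
\item[(i)] At least $s$ of the $\xi_i$ lie in a light set which is either $p\fh\setminus\{0\}$ or the difference of two ideals containing $p^t\fh$.
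\item[(ii)] Some non-empty subset of $A_0$ is $s$-stable.
\end{itemize}
If $|A_0|\le d/2$ then (i) holds. Suppose that $|A_0|>d/2\ge2rs$ and that (ii) fails. For any non-empty $A\subseteq A_0$ there is then an ideal, properly contained in the one generated by the $\xi_i$ with $i\in A$, which misses between $1$ and $s$ of these $\xi_i$. Discard the indices it misses and repeat, starting from $A_0$. Group the steps so that each group discards at least $s$ and fewer than $2s$ indices. After $r$ groups some indices remain. We obtain ideals $\fn_0\supset\cdots\supset\fn_r$, none contained in $p\fh$, with at least $s$ of the $\xi_i$ in each difference. One of these differences is light, so (i) holds by (\ref{t}).

In case (i) there are at most $1+p^{2tD^2}$ choices for the light set and $2^d$ choices for the $s$ indices. Apply (\ref{moment}) to $H_1$, with the empty stable set and $t'=D$. We find that, in the limit, a $\rho$ of type (i) exists with probability at most
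$$
(1+p^{2tD^2})\,p^{D^3}C^dp^{-s/2}.
$$
In case (ii) the reduction of $\rho$ to $H_k$ is counted by (\ref{moment}), with $U_i=\fh\setminus\{0\}$ and $t'=tD$. So are its conjugates under $H_k$, which number at least $p^{kD-tD}$. Hence, in the limit, a $\rho$ of type (ii) exists with probability at most
$$
p^{(tD)^3+tD}\,C^dp^{-kD}.
$$
Since $kD>s-D$, we obtain $\delta_H(d)\le p^K(Cp^{-1/(8r)})^d$, where $K$ depends only on $D$ and $t$. This proves the theorem with $c=1/(16r)$. \qed

\section{Proof of Theorem~\ref{GL2}}
Let $p\ge5$. Let $H'$ be the kernel of $\SL_2(\Z_p)\to\SL_2(\F_p)$ and let $H''$ be the group of elements of $\SL_2(\Z_p)$ which are upper unitriangular mod $p$. In terms of the standard basis $e,h,f$ of $sl_2$, their Lie lattices have the bases $pe,ph,pf$ and $e,ph,pf$. Both groups are just infinite. Their Frattini quotients are $sl_2(\F_p)$ and $\F_p^2$, by means of the maps
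$$
1+pA\mapsto A\ {\rm mod}\ p,\qquad\begin{bmatrix}*&u\\ pv&*\end{bmatrix}\mapsto(u,v)\ {\rm mod}\ p.
$$
Let $\rho$ be a homomorphism of $G_S$ into one of them. Let $a_i,b_i$ be the images of $\tau_{q_i},\sigma_{q_i}$ in the Frattini quotient, and let $c_i=(q_i-1)/p$. As in the last section, $[\eta,\xi]=(\log q_i)\xi$ and $\xi$ is nilpotent. This gives the following conditions.
\begin{itemize}
\item[(a)] For $H'$, the matrix $a_i$ is nilpotent and $[b_i,a_i]=c_ia_i$.
\item[(b)] For $H''$, the vector $a_i$ lies on a coordinate axis and $\det(a_i,b_i)=0$.
\end{itemize}
In (b) the first condition comes from $\det\xi=0$. The second holds because $[e,pf]=ph$ is the only bracket of basis elements which is non-zero mod $p\fh$.

\begin{lemma}\label{two}
If no prime of $S$ is $1$ mod $p^2$, the image of a non-trivial $\rho:G_S\to\GL_2(\Z_p)$ is conjugate in $\GL_2(\Q_p)$ to $H'$ or to $H''$.
\end{lemma}

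\begin{proof}
As $G_S$ is pro-$p$ with finite abelianization, $\det\rho=1$. Suppose first that the image can be conjugated into $H'$. Let $W$ be its image in $sl_2(\F_p)$. At a ramified prime, $\ad\,\eta$ has the eigenvalue $\log q_i$ of valuation $1$. So $b_i\ne0$ and $W\ne0$. The $a_i$ span $W$, and by (a) they are brackets of elements of $W$. Hence $\dim W\le\binom{\dim W}2$, so that $\dim W=3$ and the image is $H'$.

Otherwise conjugate the image into the Sylow subgroup $H''$. The kernels of the two coordinates of $H''\to\F_p^2$ are conjugates of $H'$, so neither contains the image. By (b) each axis then contains a non-zero $a_i$, and the image is $H''$.
\end{proof}

Let $H$ be $H'$ or $H''$. Its lattice lies between $p\,sl_2(\Z_p)$ and $sl_2(\Z_p)$, and the double brackets of a primitive element of $sl_2(\Z_p)$ span $sl_2(\Z_p)$. So (\ref{t}) holds with $t=3$. The last section therefore gives $\delta_H(d)\le p^{K-cd}$ for large $p$, with absolute constants $K$ and $c$.

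For small $d$ we use linking numbers. Let $W$ be the Frattini quotient of $H$ and let $w=\dim W$. Fix $a_1,\ldots,a_d$ spanning $W$ and let $Y_l\in W$ be the corresponding values of the words. Apply Proposition~\ref{one} and Lemma~\ref{box} with $Q=W\times\Gamma$, $q=q_i$ and $m=a_i$. They show that the joint law of the classes $Y_l$ mod $a_l$ and $q_l$ mod $p^2$ is asymptotically invariant under adding $a_i$ to any one $Y_l$ with $l\ne i$. Hence, given the $q_l$ mod $p^2$, the classes $Y_l$ mod $a_l$ are asymptotically uniform and independent.

Conditions (a) and (b) allow at most $2p^{w-1}$ non-zero values of $a_i$, and each of these determines $b_i$ mod $a_i$. So the mean number of surjections $G_S\to W$ satisfying the conditions is at most $3^d+o(1)$. One such surjection gives at least $p-1$, by conjugation with diagonal matrices. Thus $\delta_H(d)\le3^d/(p-1)$.

Use the first bound for $d\ge2K/c$ and the second for $d<2K/c$. We get $\delta_H(d)\le p^{-c'd}$ for all $d\ge1$ and all large $p$, with an absolute constant $0<c'<1$. The sets $S$ containing a prime $\equiv1$ mod $p^2$ have density at most $d/p$. For the others, apply Lemma~\ref{two} and sum over the possible sets of ramified primes. The upper density in Theorem~\ref{GL2} is then at most
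$$
\frac dp+2\sum_{j\ge1}\binom djp^{-c'j}.
$$
This is at most $5dp^{-c'}$ if $dp^{-c'}\le1$, and otherwise there is nothing to prove. The theorem follows with the exponent $c'/2$. \qed

\section{Proof of Theorem~\ref{count}}
We allow ramification at $p$. Let $H$ be a finite $p$-group, let $H_0\ne1$ be a normal subgroup and let $\gamma\in H$ generate $H/H_0$. For $g\in H_0$ and a tame prime $q=(1+p)^\lambda$, $\lambda\in\Z_p$, let $w(g,q)$ be the proportion of the $h\in\gamma^\lambda H_0$ with $hgh^{-1}=g^q$. Put
$$
m_q=\sum_{1\ne g\in H_0}w(g,q)
$$
for tame $q$, and $m_q=0$ for the other primes. Let $b$ be the mean value of $m_q$ over all primes.

\begin{theorem}\label{wild}
The number $b$ is a positive integer. With these values of $b$ and $m_q$, the formula of Theorem~\ref{count} gives the number of surjections $\phi:\cG\to H$ such that $\phi(\tau_p)=\gamma$, the inertia groups at the tame primes generate $H_0$, and the ramified tame primes have product at most $X$.
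\end{theorem}

Theorem~\ref{count} is the case $H_0=H$, $\gamma=1$. Only finitely many surjections are unramified outside $p$, so summing over $(H_0,\gamma)$, with $X/p$ in place of $X$ when $\gamma\ne1$, counts all $H$-extensions of $\Q$.

\begin{proof}
Let $|\Gamma|$ be the exponent of $H$. Let $P\subseteq H\times\Gamma$ be generated by $H_0$ and $g_0=(\gamma,1+p)$, and let $s$ be its class. The projection $\kappa:P\to\Gamma$ has kernel $H_0$. Let $\overline w(g)$ be the proportion of the $h\in P$ with $hgh^{-1}=g^{\kappa(h)}$. It is the mean of $w(g,q)$ over the tame primes.

Let $N\subseteq H_0$ be normal in $P$. The group $P\times\mu_{p-1}$ acts on $N\setminus\{1\}$, the pair $(h,u)$ sending $g$ to $(hgh^{-1})^{1/(u\kappa(h))}$. Let $b(N)$ be the number of orbits. Since $P$ is a $p$-group, pairs with $u\ne1$ have no fixed points. Burnside's lemma gives
\begin{equation}\label{burn}
\sum_{1\ne g\in N}\overline w(g)=(p-1)\,b(N).
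\end{equation}
In particular $b=b(H_0)$ is a positive integer, and $b(N)\le b-1$ if $N\ne H_0$.

The number to be computed does not depend on the markings, so we may average over them. By Koch's theorem, the surjections whose ramified tame primes are $q_1,\ldots,q_d$ correspond to the tuples $g\in(H_0\setminus\{1\})^d$ which normally generate $H_0$ in $P$ and satisfy
$$
Y_ig_iY_i^{-1}=g_i^{\kappa(Y_i)}\qquad(1\le i\le d).
$$
For such tuples $g_0,\ldots,g_d$ generate $P$, and $\kappa(Y_i)$ is the class of $q_i$. We compare the count with
$$
\Sigma=\sum_{n\le X}\mu^2(n)\prod_{q|n}m_q=\sum_{q_1\cdots q_d\le X}\ \sum_{g\in(H_0\setminus\{1\})^d}\ \prod_iw(g_i,q_i).
$$
As $m_q$ depends only on $q$ modulo a power of $p$, the Selberg-Delange method (\cite{Te}, II.5) shows that $\Sigma$ is the stated main term up to $O(X(\log X)^{b-2})$.

Let $\omega(n)$ be the number of prime factors of $n$. For every $C$ we have $\sum_{n\le X}C^{\omega(n)}\ll X(\log X)^{O(1)}$. By Lemma~\ref{box}(b) and the Cauchy-Schwarz inequality, the $n$ outside the good boxes therefore contribute a negligible multiple of $X$ to both sides. So does the sum, over all $n$ and $g$, of errors of type $\approx$.

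Fix a good box and a tuple $g$. Let $A$ be the set of the indices $i$ of large cells such that the value $g_i$ occurs more than $s$ times among the large cells. Then $A$ is $s$-stable and omits at most $s|P|$ large cells. Let $N$ be the normal closure of $\{g_i:i\in A\}$.

If $N=H_0$, Theorem~\ref{gen} shows that the $Y_i$ are uniform and independent in their cosets of $H_0$, up to $\approx$. So $g$ is counted with probability $\approx\E\prod_iw(g_i,q_i)$, which is its contribution to $\Sigma$.

Suppose $N\ne H_0$. If $g$ does not normally generate $H_0$, it is never counted. If it does, Theorem~\ref{gen} shows that $(Y_i)_{i\in A}$ is uniform in $P^A$, up to $\approx$. In either case the probability that $g$ is counted is at most $\prod_{i\in A}\overline w(g_i)$, up to $\approx$. The same bound holds for $\E\prod_iw(g_i,q_i)$, because each large cell is equidistributed in $\Gamma$. If the box has $d_0$ small and $d_1$ large cells, (\ref{burn}) shows that the sum of these bounds over all $g$ with $N\ne H_0$ is
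$$
\ll|P|^{d_0}\sum_{j\le s|P|}\binom{d_1}j\bigl((p-1)(b-1)\bigr)^{d_1-j}\ll_\epsilon|P|^{d_0}\bigl((p-1)(b-1+\epsilon)\bigr)^{d_1}.
$$
The last expression is $f(n)$, where $f$ is a non-negative multiplicative function, bounded on primes and supported on the squarefree products of tame primes. By \cite{Te}, III.3,
$$
\sum_{n\le X}f(n)\ll\frac X{\log X}\exp\Bigl(\sum_{q\le X}\frac{f(q)}q\Bigr)\ll X(\log X)^{b-2+\epsilon}(\log X_1)^{|P|}.
$$
Since $\log X_1$ is a power of $\log\log X$ and $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{FIMR}
\bibitem[AB]{AB} B. Alberts and A. Bucur, {\it Counting number fields using multiple Dirichlet series}, arXiv:2602.23619.
\bibitem[BE]{BE} N. Boston and J. S. Ellenberg, {\it Random pro-$p$ groups, braid groups, and random tame Galois groups}, Groups Geom. Dyn. 5 (2011), 265--280.
\bibitem[Fe]{Fe} J. Feuerpfeil, {\it Bockstein spectral sequences and applications to the tame Fontaine Mazur conjecture}, arXiv:2608.10811.
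\bibitem[FHL]{FHL} J. Feuerpfeil, O. Hamza and D. Lim, {\it Tame Galois groups, linking numbers and mildness}, arXiv:2606.01083.
\bibitem[FM]{FM} J.-M. Fontaine and B. Mazur, {\it Geometric Galois representations}, in Elliptic Curves, Modular Forms and Fermat's Last Theorem, International Press, 1995, 41--78.
\bibitem[FIMR]{FIMR} J. B. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, {\it The spin of prime ideals}, Invent. Math. 193 (2013), 697--749.
\bibitem[GK]{GK} J. Gonz\'alez-S\'anchez and B. Klopsch, {\it Analytic pro-$p$ groups of small dimensions}, J. Group Theory 12 (2009), 711--734.
\bibitem[GT]{GT} B. Green and T. Tao, {\it Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.
\bibitem[Ko]{Ko} H. Koch, {\it Galois Theory of $p$-Extensions}, Springer, 2002.
\bibitem[KP]{KP} P. Koymans and C. Pagano, {\it Malle's conjecture for fair counting functions}, arXiv:2309.04838.
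\bibitem[La]{La} J. Labute, {\it Linking numbers and the tame Fontaine-Mazur conjecture}, Ann. Math. Qu\'ebec 38 (2014), 61--71; arXiv:1308.5920.
\bibitem[LO]{LO} J. C. Lagarias and A. M. Odlyzko, {\it Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977, 409--464.
\bibitem[LS]{LS} R. J. Lemke Oliver and A. Smith, {\it Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.
\bibitem[Mo]{Mo} M. Morishita, {\it On certain analogies between knots and primes}, J. Reine Angew. Math. 550 (2002), 141--167.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, {\it Cohomology of Number Fields}, 2nd ed., Springer, 2008.
\bibitem[Oe]{Oe} J. Oesterl\'e, {\it R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$}, Invent. Math. 66 (1982), 325--341.
\bibitem[Ra]{Ra} R. Ramakrishna, {\it Lifting Galois representations}, Invent. Math. 138 (1999), 537--562.
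\bibitem[Sm]{Sm} A. Smith, {\it $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.
\bibitem[St]{St} H. M. Stark, {\it Some effective cases of the Brauer-Siegel theorem}, Invent. Math. 23 (1974), 135--152.
\bibitem[Te]{Te} G. Tenenbaum, {\it Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Amer. Math. Soc., 2015.
\bibitem[Wo]{Wo} M. M. Wood, {\it On the probabilities of local behaviors in abelian field extensions}, Compos. Math. 146 (2010), 102--128.
\end{thebibliography}
\end{document}
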